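\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{algorithm}[theorem]{Algorithm}
\newtheorem{remark}[theorem]{Remark}
\def\E{\mathcal{E}}
\def\T{\mathbb{T}}
\def\Z{\mathbb{Z}}
\def\R{\mathbb{R}}
\def\N{\mathcal{N}}
\def\C{\mathcal{C}}
\def\ep{\epsilon}
\def\id{\mathrm{id}}
\newcommand{\av}[1]{\langle #1\rangle}

\title[KAM theory at the critical regularity]
{KAM theory for equilibria in 1-D quasi-periodic media at the critical regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider Frenkel-Kontorova models in a medium with $d$ frequencies,
and equilibria whose frequency is Diophantine with exponent $\tau\ge d$.

We prove an \emph{a-posteriori} KAM theorem for forces in the Besov space
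$B^{2\tau+1}_{p,2}$, $p>1$. This includes the Sobolev space $H^{2\tau+1}$
and, when $2\tau$ is an integer, $C^{2\tau+1}$. No Dini condition is
needed. The solution is unique, up to a phase, among all continuous ones.

The result is sharp. For all $\tau\ge d$ and $q>2$ there are frequencies
for which smooth forces, arbitrarily small in $B^{2\tau+1}_{\infty,q}$,
destroy the continuous hull function. When $\tau=d$, every admissible
frequency has this property.
\end{abstract}
\maketitle

\section{Introduction}
We consider chains $\{u_n\}_{n\in\Z}$ with formal energy
\begin{equation}\label{energy}
\mathscr S(u)=\sum_n\tfrac12(u_{n+1}-u_n)^2-V(\alpha u_n),
\end{equation}
where $V:\T^d\to\R$, $\alpha\in\R^d$ and $d\ge1$. Write
$\partial=\alpha\cdot D$ and $U=\partial V$. Equilibria satisfy
$u_{n+1}+u_{n-1}-2u_n+U(\alpha u_n)=0$.
A continuous family of quasi-periodic equilibria allows the chain to
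slide. Our goal is to determine how much regularity of $U$ is needed for
such a family to persist. The answer is in Theorems~\ref{main},
\ref{sharp} and Corollary~\ref{classification}.

Su and de la Llave \cite{SL12} proved an a-posteriori KAM theorem for this
model, for $U$ analytic or of class $C^{m+34\tau+1}$, $m>2\tau+\frac12$,
where $\tau$ is the Diophantine exponent. See \cite{AS} for Gevrey and
long-range versions. Close to the integrable case, the invariant curve
theorem of Huang, Li and Liu \cite{HLL} requires $C^r$ with $r>2\tau+1$ and
$\tau>d$. The endpoint was reached by Herman \cite{He86} for $d=\tau=1$.
He showed that $C^3$ suffices, using Sobolev spaces and a result of Meyer,
and that case of Theorem~\ref{main} is essentially his.

For Hamiltonian systems the critical class is $C^{2\tau+2}$, which
corresponds to the regularity of $V$. It has been reached under Dini
conditions \cite{Al,TL,Pa}. For vector fields on the torus,
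P\"oschel \cite{Po} requires summability of the $L^2$ norms of the dyadic
blocks. These are all $\ell^1$ conditions on the scales, and they keep the
derivative of the conjugacy bounded. Whether the critical class alone
suffices is recorded as open in \cite{Pa}. We answer the corresponding
question for \eqref{energy}; we do not treat general Hamiltonians.

In the opposite direction, the counterexamples of
\cite{He83,Ma88,Wa,CW} for Diophantine frequencies are small in spaces with
strictly fewer derivatives than the critical number. Ours have the
critical number of derivatives, and they appear to be new also for
$d=\tau=1$.

\subsection{Hull function and external forces}
Fix $\omega\in\R$ and put $\beta=\omega\alpha$. For $f$ on $\T^d$ we write
$\av f$ for its average and
\[
f_\pm=f(\cdot\pm\beta),\qquad\nabla f=f_+-f,\qquad\nabla^-f=f-f_-,\qquad
\Delta=\nabla^-\nabla .
\]
We look for $u_n=n\omega+h(n\beta)$. As in \cite{SL12}, we allow any
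$U:\T^d\to\R$ and add a constant force $\lambda$, which is an unknown:
\begin{equation}\label{hull}
\E_U[h,\lambda]\equiv\Delta h+U\circ H+\lambda=0,\qquad H=\id+\alpha h .
\end{equation}
If $h$ is a solution, so is $h^t(\sigma)=t+h(\sigma+t\alpha)$. We set
\[
l=1+\partial h=\det DH,\qquad A=l\,l_+,\qquad\mu=\av{1/A}^{-1}.
\]
If $h\in C^1$ and $l>0$, then $H$ is a diffeomorphism, $\av l=1$, and
$\mu\le1$ by Jensen's inequality. Subscripts and tildes on $h$ carry over
to $H$, $l$, $A$.

\subsection{The methods}
We use the factorization of Levi and Moser \cite{LM}, which is also the
basis of \cite{SL12}, in a linearly convergent scheme of the kind found in
\cite{Ru10,Po}. The corrections are only square summable, so $l$ and $1/l$
need not stay bounded. We control their moments instead. This mechanism is
familiar for circle maps \cite{He86,KO}; see also \cite{LW}, where
$\ell^1$ is shown to be the threshold for a $C^1$ conjugacy.

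For the counterexamples we let $l$ grow like a Riesz product. This makes
the effective stiffness $\mu$ small and amplifies later perturbations. We
then adapt two classical arguments: focusing of orbits \cite{Ma84}, and a
pendulum with a small bump \cite{He83,Ma88}.

\section{Function spaces and preliminary estimates}
\subsection{Spaces}
Let $S_K$, $K\ge1$, be the Fourier multiplier $\varphi(k/K)$, where
$\varphi$ is smooth and radial, $\varphi=1$ on $|k|\le\frac12$ and
$\varphi=0$ on $|k|\ge1$. We write $\|\cdot\|_s$ for the $L^s$ norm. The
$B^r_{p,q}$ norm of $f$ is the $\ell^q$ norm of the sequence $\|S_1f\|_p$,
$2^{jr}\|(S_{2^j}-S_{2^{j-1}})f\|_p$, $j\ge1$.

We recall \cite{ST} that $H^r=B^r_{2,2}$, that $C^r=B^r_{\infty,\infty}$ for
$r\notin\Z$, that $B^r_{p,2}\subset C^0$ for $r>d/p$, and that
$B^1_{s,2}\subset W^{1,s}$ for $2\le s<\infty$. By interpolation,
composition with a $C^N$ diffeomorphism is bounded on $B^r_{p,2}$ for
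$0<r<N$, $1<p<\infty$.

At scale $K$ we use $\|f\|_{K,j,s}=\max_{i\le j}K^{-i}\|D^if\|_s$. The
following properties are standard, and their constants do not depend on
$K$.
\begin{itemize}
\item[(N1)] $\|S_Kf\|_{K,j,s}\le C\|f\|_s$ and
$\|(1-S_K)f\|_{K,j,s}\le CK^{-j}\|D^jf\|_s$.
\item[(N2)] There is $\delta_0>0$ such that, if $j\ge1$,
$K\|g\|_{K,j,\infty}\le\delta_0$ and $\Psi=\id+\mathrm{const}+\alpha g$,
then $\Psi$ is a diffeomorphism with Jacobian in $[\frac12,2]$, and
$\|f\circ\Psi\|_{K,j,s}\le C\|f\|_{K,j,s}$.
\item[(N3)] Let $0<t<j$. Then
$\|f\|_{B^t_{\infty,1}}\le CK^t\|f\|_{K,j,\infty}$. If $K_n=K_0b^n$ with
$b\ge2$, then
$\|\sum f_n\|_{B^t_{s,2}}^2\le C_b\sum K_n^{2t}\|f_n\|_{K_n,j,s}^2$.
\end{itemize}

\subsection{Diophantine properties}
Let $\|x\|_\Z=\operatorname{dist}(x,\Z)$. Throughout the paper we assume
\begin{equation}\label{dio}
\|k\cdot\beta\|_\Z\ge\nu|k|^{-\tau}\qquad\forall k\in\Z^d\setminus\{0\}.
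\end{equation}
By Dirichlet's theorem, $\tau\ge d$. Since
$|k\cdot\alpha|\ge\nu|k|^{-\tau}/|\omega|$, every smooth $U$ with
$\av U=0$ is $\partial V$ for a smooth $V$.

\begin{lemma}\label{lattice}
Let $\tau=d$ and $\Lambda_K=\{(K(j\beta-m),j/K^d):j\in\Z,\ m\in\Z^d\}$.
\begin{itemize}
\item[(i)] The lattices $\Lambda_K$, $K\ge1$, form a relatively compact
family. In particular, they are $c_0$-separated for some $c_0\in(0,1]$.
\item[(ii)] For each small $\varrho>0$ there is $L$ such that every
translate of every $\Lambda_K$ contains a point $(z,s)$ with
$|z|\le\varrho$, $|s|\le L$.
\item[(iii)] There is a sequence $k\to\infty$ in $\Z^d$ with
$\|k\cdot\beta\|_\Z\le C|k|^{-d}$ and $|k|\le C|k\cdot\alpha|$.
\end{itemize}
\end{lemma}
\begin{proof}
The dual lattices $\{(k/K,K^d(n-k\cdot\beta))\}$ are unimodular and, by
\eqref{dio}, have no short vectors. Mahler's compactness criterion gives
(i), and shows that both families are $C_0$-dense for some $C_0$. For (ii),
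apply this to $\Lambda_{KC_0/\varrho}$ and rescale. For (iii), take a point
of the dual lattice within $C_0$ of $(2C_0\alpha/|\alpha|,0)$.
\end{proof}

\subsection{Cohomology equations}
The next lemma uses R\"ussmann's way of summing the divisors \cite{Ru75}.

\begin{lemma}\label{cohom}
Let $1<s\le2$ and $\av f=0$. The solution of zero average of
$\nabla\phi=S_Kf$, or of $\nabla^-\phi=S_Kf$, satisfies
$\|\phi\|_{K,j,\infty}\le C\nu^{-1}K^\tau\|f\|_s$.
\end{lemma}
\begin{proof}
The points $k\cdot\beta$, $|k|\le K$, are $\nu(2K)^{-\tau}$-separated
mod $1$. Hence
$\sum_{0<|k|\le K}\|k\cdot\beta\|_\Z^{-s}\le C(\nu^{-1}K^\tau)^s$. The
H\"older and Hausdorff-Young inequalities now bound $\sum|\hat\phi_k|$.
\end{proof}

\section{Statement of the main results}
\subsection{Statement of the existence result}
\begin{theorem}\label{main}
Let $1<p\le\infty$ and $2\tau+1\le r<N$, with $N$ an integer. Let
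$U\in B^r_{p,2}$, $h_0\in C^{N+2}$, $\lambda_0\in\R$ and
$e=\E_U[h_0,\lambda_0]$. We assume
\begin{itemize}
\item[(H1)] The Diophantine property \eqref{dio}.
\item[(H2)] Non-degeneracy: $\|h_0\|_{C^{N+2}}\le M$ and
$1+\partial h_0\ge1/M$.
\item[(H3)] $\|e\|_{B^{2\tau+1}_{p,2}}\le\ep^*\nu^2$, where $\ep^*>0$
depends only on $d,\alpha,\tau,p,r,N,M$.
\end{itemize}
Then \eqref{hull} has a continuous solution $h$, with $\lambda=-\av U$, and
for every $s<\infty$
\[
\|h-h_0\|_{B^{r-2\tau}_{s,2}}\le C_s\,\nu^{-2}\|e\|_{B^r_{p,2}},
\qquad h\in W^{1,s},\qquad 1/l\in L^s .
\]
The translates $h^t$ are the only continuous solutions.
\end{theorem}

\begin{remark}
With $h_0=0$, $p=2$ and $r=2\tau+1$, the only hypothesis on the force is
that it is small in $H^{2\tau+1}$. In general, an error in $H^m$ gives a
correction in $H^{m-2\tau}$, where \cite{SL12} obtains $H^{m-4\tau}$. The
threshold $\ep^*$ does not depend on $U$.
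\end{remark}

\subsection{Statement of the breakdown result}
\begin{theorem}\label{sharp}
Assume \eqref{dio} and one of the following:
\begin{itemize}
\item[(a)] $\tau=d$;
\item[(b)] $\tau>d$, and the continued fraction denominators $Q_j$ of the
first component $\beta_1$ satisfy
$C^{-1}Q_j^\tau\le Q_{j+1}\le CQ_j^\tau$ for all $j$.
\end{itemize}
Let $2<q\le\infty$ and $\ep>0$. Then there is $V\in C^\infty(\T^d)$ such
that $U=\partial V$ satisfies $\|U\|_{B^{2\tau+1}_{\infty,q}}<\ep$, and
\eqref{hull} has no continuous solution for any $\lambda$.
\end{theorem}

\section{Proof of Theorem \ref{main}}
\subsection{Motivation for the iterative step}
An additive correction $w$ produces an error $\partial^2U\,w^2$, which is
too large at the critical regularity. We therefore correct by composition.
Given $w$, put
\begin{gather*}
\Phi=\id+\alpha w,\qquad\tilde h=w+h\circ\Phi,\qquad v=\nabla w,\\
\Psi^\pm_t=\id\pm\beta+\alpha\big((1-t)w+tw_\pm\big),
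\end{gather*}
so that $\tilde H=H\circ\Phi$. Let
$G(\theta,t)=\int_0^tl(\theta+t'\alpha)\,dt'$. Since
$\Phi(\theta\pm\beta)=\Phi(\theta)\pm\beta+\alpha(w_\pm-w)$, we have
\begin{equation}\label{exact}
\E_U[\tilde h,\lambda]=\E_U[h,\lambda]\circ\Phi+G(\Phi+\beta,v)+G(\Phi-\beta,-v_-)
\end{equation}
and, for any $X\in C^1$,
\begin{equation}\label{shift}
X(\Phi-\beta)=(X\circ\Phi)_-+v_-\int_0^1(\partial X)\circ\Psi_t^-\,dt .
\end{equation}
Multiply \eqref{exact} by $l\circ\Phi$, expand $G$ by Taylor's formula, and
use \eqref{shift} with $X=A$. We obtain
\begin{equation}\label{key}
(l\circ\Phi)\,\E_U[\tilde h,\lambda]
=(l\,\E_U[h,\lambda])\circ\Phi+\nabla^-\big((A\circ\Phi)v\big)+R_1,
\end{equation}
where
\[
R_1=(l\circ\Phi)\int_0^1(1-t)\big[v^2(\partial l)\circ\Psi_t^+
+v_-^2(\partial l)\circ\Psi_t^-\big]dt
-v_-^2\int_0^1(\partial A)\circ\Psi_t^-\,dt .
\]
These identities hold for merely continuous $w$. The remainder does not
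involve $U$, and it is quadratic in $v$, which at scale $K$ is smaller than
$w$ by a factor $K^{-\tau}$.

\subsection{Formulation of the iterative step}
We keep the error in the form
\begin{equation}\label{split}
l\,\E_U[h,\lambda]=E-\nabla^-(A\xi).
\end{equation}
A step passes from scale $K$ to scale $K'=bK$, where $b\ge2$, and adds a
term $P$ to the force.

\begin{algorithm}\label{alg}
Given \eqref{split} and $P$:
\begin{itemize}
\item[1)] Put $\tilde\lambda=\lambda-\av E$ and $E^1=E-\av E\,l$.
\item[2)] Solve $\nabla^-J=S_{K'}E^1$, choosing the constant in $J$ so that
$\xi^1=\xi-J/A$ has zero average. Put $E^2=(1-S_{K'})E^1$.
\item[3)] Put $v=S_{K'}\xi^1$ and solve $\nabla w=v$, $\av w=0$. This defines
$\tilde h$.
\item[4)] With $m=1+\partial w$, $Y=(A\circ\Phi)(\xi^1\circ\Phi-v)$ and
$R_2=v_-\int_0^1(\partial(A\xi^1))\circ\Psi_t^-dt$, put
\[
\tilde\xi=m_+Y/\tilde A,\qquad
\tilde E=m(E^2\circ\Phi+R_1+R_2)+Y\partial v+\tilde l\,(P\circ\tilde H).
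\]
\end{itemize}
\end{algorithm}

The new objects satisfy \eqref{split} for the force $U+P$. Indeed, after 2)
we have $l\,\E_U[h,\tilde\lambda]=E^2-\nabla^-(A\xi^1)$. By \eqref{key} and
\eqref{shift},
\[
(l\circ\Phi)\,\E_U[\tilde h,\tilde\lambda]=E^2\circ\Phi+R_1+R_2-\nabla^-Y .
\]
Now multiply by $m$, and use $\tilde l=m\,(l\circ\Phi)$ and
$m\nabla^-Y=\nabla^-(m_+Y)-Y\partial v$.

\subsection{Estimates on the iterative step}
We measure $h$ by the pointwise condition
\begin{equation}\label{D}
l>0,\qquad|D^jh|\le\kappa K^{j-1}l\quad(2\le j\le N+2),\qquad\kappa\le1,
\end{equation}
and by the moments of $\Gamma(Dh)$, where
$\Gamma(z)=1+|z|^2+(1+\alpha\cdot z)^{-2}$. Constants denoted by $C$ or
$C_s$ in this subsection are independent of $K$, $\nu$ and $b$, while $C_b$
may depend on $b$.

\begin{lemma}\label{moments}
Assume \eqref{D} and $K'\|w\|_{K',N+2,\infty}\le\delta\le\delta_0$. Then
$\tilde h$ satisfies the bounds on $D^j\tilde h$ in \eqref{D} at scale $K'$,
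with $\tilde\kappa=C(\kappa/b+\delta)$. Moreover, for every $s\ge1$,
\[
\av{\Gamma(D\tilde h)^s}\le\big(1+C_s(\kappa+\delta)\delta\big)\av{\Gamma(Dh)^s}.
\]
\end{lemma}
\begin{proof}
For $j\ge2$, $D^j\tilde h$ is the sum of $(l\circ\Phi)D^jw$ and of terms
$(D^ih\circ\Phi)[D^{j_1}\Phi,\dots,D^{j_i}\Phi]$ with $i\ge2$ and
$\sum j_a=j$. Each of the latter is at most
$C\kappa K^{i-1}K'^{\,j-i}\,l\circ\Phi$. Since $l\circ\Phi\le2\tilde l$, the
first claim follows.

Let $F=\Gamma^s$ and $\ell(z)=1+\alpha\cdot z>0$. Direct differentiation
gives $\ell^j|D^jF|\le C_sF$ for $j=1,2$. Also
$F(z+\ell(z)\zeta)\le C_sF(z)$ when $|\zeta|\le C\delta_0$, provided
$\delta_0$ is small. Since $D\tilde h=Dh\circ\Phi+(l\circ\Phi)Dw$, Taylor's
formula gives
\[
F(D\tilde h)\le(1+C_s\delta^2)\,F(Dh)\circ\Phi+\big(l\,DF(Dh)\big)\circ\Phi\cdot Dw .
\]
A change of variables gives
$\av{F(Dh)\circ\Phi}=\av{F(Dh)}-\av{(F(Dh)\circ\Phi)\,\partial w}$. Hence
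\[
\av{F(D\tilde h)}\le(1+C_s\delta^2)\av{F(Dh)}+\av{Z\circ\Phi\cdot Dw},
\qquad Z=l\,DF(Dh)-\alpha F(Dh).
\]
By \eqref{D}, $|DZ|\le C_s\kappa KF(Dh)$. We integrate the last term by
parts and use $\|w\|_\infty\le\delta/K'$.
\end{proof}

We may assume $p\le2$. Put $p_0=(1+p)/2$ and
\[
x=\nu^{-2}K^{2\tau+1}\|E\|_{K,N,p_0},\qquad
y=\nu^{-1}K^{\tau+1}\|\xi\|_{K,N+1,4}.
\]
Define $\tilde x,\tilde y$ in the same way at scale $K'$. We fix
$s_0=s_0(p,N)$ large enough for the H\"older inequalities below, assume
\begin{equation}\label{M}
\av{\Gamma(Dh)^{s_0}}\le M_0,
\end{equation}
and let the constants depend on $M_0$.

\begin{lemma}\label{step}
Assume \eqref{D} and \eqref{M}. Then
$K'\|w\|_{K',N+2,\infty}\le\delta:=C_b(x+y)$. Suppose also that
$\delta\le\delta_0$, that $\tilde h$ satisfies \eqref{D} at scale $K'$ and
\eqref{M}, and that $P$ has spectrum in $|k|\le K'$. Then
\begin{align*}
\tilde x&\le Cb^{2\tau+1-N}x+C_b(x+y)^2+C\nu^{-2}K'^{\,2\tau+1}\|P\|_p,\\
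\tilde y&\le Cb^{\tau-N}y+C_bx+C_b(x+y)^2 .
\end{align*}
\end{lemma}
\begin{proof}
By \eqref{D}, $|D^j\log l|\le CK^j$ for $1\le j\le N+1$. So \eqref{M}
bounds $\|l^{\pm1}\|_{K,N+1,s}$ and $\|A^{\pm1}\|_{K,N+1,s}$ for all the
exponents $s$ that we use. In particular
$\|E^1\|_{K,N,p_0}\le C\|E\|_{K,N,p_0}$, and by (N1)
\[
\|E^2\|_{K',N,p_0}\le Cb^{-N}\|E\|_{K,N,p_0}.
\]
Let $J^0=J-\av J$. Then $\xi^1=\xi^a-\xi^b$, where
\[
\xi^a=\xi-\mu\av\xi/A,\qquad\xi^b=(J^0-\mu\av{J^0/A})/A .
\]
We have $\|\xi^a\|_{K,N+1,4}\le C\|\xi\|_{K,N+1,4}$, and Lemma~\ref{cohom}
gives $\|\xi^b\|_{K',N+1,4}\le C\nu^{-1}K'^{\,\tau}\|E\|_{p_0}$. Therefore
\begin{align}
\nu^{-1}K'^{\,\tau+1}\big(\|\xi^1\|_{K',N+1,4}+\|v\|_{K',N+2,4}\big)&\le C_b(x+y),\label{xi1}\\
\nu^{-1}K'^{\,\tau+1}\|\xi^1-v\|_{K',N+1,4}&\le Cb^{\tau-N}y+C_bx.\label{xi2}
\end{align}
The bound on $w$ follows from \eqref{xi1} and Lemma~\ref{cohom}.

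Next,
\[
\tilde\xi=\frac{l\circ\Psi_0^+}{m\;l\circ\Psi_1^+}
\Big[(\xi^1-v)\circ\Phi+w\int_0^1\partial v(\id+t\alpha w)\,dt\Big].
\]
The first factor is bounded by $C$ in $\|\cdot\|_{K',N+1,\infty}$. This
follows from the bounds on $D^j\log l$ and from
$|\Psi_0^+-\Psi_1^+|\le C/K'$. Then (N2), \eqref{xi1} and \eqref{xi2} give
the estimate for $\tilde y$.

Each term of $R_1$, $R_2$ and $Y\partial v$ is a product of two factors $l$
and two factors $v$ or $\xi^1$. One of the four is differentiated once, and
they may be translated or composed with maps as in (N2). We use H\"older's
inequality with $1/p_0=\frac14+\frac14+2/s$, which is possible because
$p_0<2$. These terms are then at most
$C_bK'\big(\nu K'^{-\tau-1}(x+y)\big)^2$ in $\|\cdot\|_{K',N,p_0}$.

Finally, $|D^j\tilde H|\le CK'^{\,j-1}\Gamma(D\tilde h)^{1/2}$ for
$1\le j\le N$. So, for $j\le N$,
\[
K'^{-j}\big|D^j\big(\tilde l\,(P\circ\tilde H)\big)\big|
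\le C\,\Gamma(D\tilde h)^{N+2}\sum_{i\le N}K'^{-i}\,\tilde l^{1/p}\,|D^iP|\circ\tilde H .
\]
Since $\|\tilde l^{1/p}\,g\circ\tilde H\|_p=\|g\|_p$ and $p_0<p$, the
H\"older and Bernstein inequalities bound the right side in $L^{p_0}$ by
$C\|P\|_p$.
\end{proof}

\subsection{Convergence of the procedure}
Put $P=e\circ H_0^{-1}$ and $U_0=U-P$, so that
$\E_{U_0}[h_0,\lambda_0]=0$. The Besov norms of $P$ are bounded by constants
times those of $e$. Choose $K_0$ and $M_0$, in terms of $M$, so that $h_0$
satisfies \eqref{D} with $\kappa_0=1$ and \eqref{M} with $M_0/2$. Let
\[
K_n=K_0b^n,\qquad U_n=U_0+S_{K_n}P\ \ (n\ge1),\qquad P_n=U_{n+1}-U_n .
\]
We run Algorithm~\ref{alg} from $E=\xi=0$, adding $P_n$ at step $n$.

Let $a=r-2\tau-1\ge0$ and $\vartheta=\frac12b^{-a}$. Since $r<N$, we can fix
$b$ so that $Cb^{2\tau+1-N}\le\vartheta/4$ in Lemma~\ref{step} and
$C/b\le\frac12$ in Lemma~\ref{moments}. Then we fix $\varsigma>0$ with
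$\varsigma C_b\le\vartheta/4$. From now on constants may depend on $b$. Put
\[
z_n=x_n+\varsigma y_n,\qquad c_n=\nu^{-2}K_{n+1}^{2\tau+1}\|P_n\|_p .
\]
Then $\|c\|_{\ell^2}\le C\ep^*$ and
$\|(K_n^ac_n)\|_{\ell^2}\le C\nu^{-2}\|e\|_{B^r_{p,2}}$.

We claim that, if $\ep^*$ is small, then for all $n$ the function $h_n$
satisfies \eqref{D} and \eqref{M}, and
\begin{equation}\label{rec}
z_{n+1}\le\vartheta z_n+Cc_n .
\end{equation}
Suppose that $h_0,\dots,h_n$ satisfy \eqref{D}, \eqref{M}, and that
\eqref{rec} holds for the indices below $n$. Then $(z_j)_{j\le n}$ and
$(\delta_j)_{j\le n}$ have $\ell^2$ norm at most $C\ep^*$. From
$\kappa_{j+1}\le\kappa_j/2+C\delta_j$ we get $\kappa_{n+1}\le1$ and
\[
\sum_{j\le n}(\kappa_j+\delta_j)\delta_j\le C\ep^* .
\]
By Lemma~\ref{moments}, $h_{n+1}$ satisfies \eqref{M}. Lemma~\ref{step} now
gives $z_{n+1}\le\frac\vartheta2z_n+Cz_n^2+Cc_n$, and \eqref{rec} follows.
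This proves the claim.

Lemma~\ref{moments} also gives $\sup_n\av{\Gamma(Dh_n)^s}\le C_s$ for every
$s$. By \eqref{rec},
$\|(K_n^a\delta_n)\|_{\ell^2}\le C\nu^{-2}\|e\|_{B^r_{p,2}}$. Since
$h_{n+1}-h_n=w_n\int_0^1l_n(\id+t\alpha w_n)\,dt$, we have
\[
\|h_{n+1}-h_n\|_{K_{n+1},N+1,s}\le C_s\delta_n/K_{n+1}.
\]
By (N3), $h_n$ converges in $B^{r-2\tau}_{s,2}$ to a function $h$ satisfying
the stated bound. In particular it converges in every $W^{1,s}$ and
uniformly. Fatou's lemma gives $1/l\in L^s$.

The $\lambda_n$ converge because $\sum|\av{E_n}|<\infty$, and $U_n\to U$
uniformly. By \eqref{split} and H\"older's inequality,
$\E_{U_n}[h_n,\lambda_n]\to0$ in $L^1$. So $h$ solves \eqref{hull}. The
remaining claims of Theorem~\ref{main} are contained in the next lemma.

\section{Uniqueness and vanishing lemma}
We use the comparison argument of Aubry-Mather theory. For (iv) see also
\cite{SL17}.

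\begin{lemma}\label{unique}
Let $U$ be continuous and let $(h,\lambda)$ be a continuous solution of
\eqref{hull}.
\begin{itemize}
\item[(i)] Every continuous solution is of the form $(h^t,\lambda)$.
\item[(ii)] $h^t(\sigma)$ is strictly increasing in $t$.
\item[(iii)] $\lambda=-\av U$. In particular, $\lambda=0$ if $U=\partial V$.
\item[(iv)] If $U=\partial V$, every finite segment of
$u^t_n=n\omega+h^t(n\beta)$ minimizes \eqref{energy} among segments with the
same endpoints.
\end{itemize}
\end{lemma}
\begin{proof}
Let $(h_1,\lambda_1)$ be another solution. Let $t$ be the least number such
that $h^{t'}\ge h_1$ for all $t'\ge t$. Then $g=h^t-h_1\ge0$ has a zero, and
at any zero $g_++g_-=\lambda_1-\lambda$. So $\lambda_1\ge\lambda$, and
equality holds by symmetry. The zero set of $g$ is then invariant under
translation by $\beta$, so $g\equiv0$. This proves (i).

Taking $h_1=h$ and averaging gives $t=0$, so $h^{t'}\ge h$ for $t'>0$.
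Equality at one point would propagate in the same way, which is impossible
because the averages differ. This proves (ii).

Let $h_\ep$ be a mollification of $h$ by a positive kernel. Then $l_\ep>0$,
$\av{l_\ep}=1$, $\av{l_\ep\Delta h_\ep}=0$ and
$\av{l_\ep\,U\circ H_\ep}=\av U$. Hence
$\lambda+\av U=\av{l_\ep\,\E_U[h_\ep,\lambda]}\to0$, which is (iii).

For (iv), a minimizer with the given endpoints exists and is an
equilibrium. If it differed from $u^t$, some $u^{t'}$ with $t'\ne t$ would
touch it from one side at an interior site. The contact would propagate to
the endpoints, contradicting (ii).
\end{proof}

\section{Proof of Theorem \ref{sharp}}
It is enough to treat $q<\infty$ and to find a smooth $U$ of zero average.
In case (b) we may take $d=\alpha=1$. Indeed, if $U_1$ is an example on $\T$
for the frequency $\beta_1$, put $U(\sigma)=U_1(\sigma_1)/\alpha_1$. By
Lemma~\ref{unique}(i), a solution $h$ for $U$ would depend only on
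$\sigma_1$, and $\alpha_1h$ would be a solution for $U_1$.

We fix a sequence of \emph{resonances} $k\to\infty$ such that
\[
\|k\cdot\beta\|_\Z\le C|k|^{-\tau},\qquad k/(k\cdot\alpha)\to\gamma\in\R^d .
\]
Note that $\gamma\cdot\alpha=1$. In case (a) the sequence comes from
Lemma~\ref{lattice}. In case (b) we take $k=Q_j$ with $j$ even. Constants
$C,c$ now depend only on $\alpha,\omega,\tau,q$ and this sequence.

\subsection{The cost of a perturbation}
We call $h\in C^\infty$ \emph{admissible} if $l>0$ and
$|Dh-(l-1)\gamma|<1$. It solves \eqref{hull}, with $\lambda=0$, for the force
$U_h=-(\Delta h)\circ H^{-1}$, which has zero average. We put
\[
\C(h)=\mu\av{l^2},\qquad\rho=\zeta(l)/\av{\zeta(l)},
\]
where $\zeta$ is a fixed smooth function, $0\le\zeta\le1$, with $\zeta=0$
below $\frac14$ and $\zeta=1$ above $\frac12$. Since $\av l=1$, the
Cauchy-Schwarz inequality shows that $\{l\ge\frac12\}$ has measure at least
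$1/(4\av{l^2})$. So $\mu\rho\le4\C(h)$. On the support of $\rho$,
admissibility bounds $(DH)^{-1}=I-\alpha\otimes Dh/l$ by $C$.

Let $j_0=\lfloor2\tau\rfloor+2$, and fix $j_1$ large in terms of $\tau$ and
$d$. A \emph{bound} for $h$ is any number
$\N\ge2+\|h\|_{C^{j_1}}+\|1/l\|_\infty$. Note that $\C(h)\ge\mu\ge\N^{-2}$.
We write $f=O(\varrho)$ when $\|f\|_{K,j_0,\infty}\le\N^C\varrho$.

\begin{lemma}\label{cost}
Suppose that $\|g\|_{K,j_0,\infty}\le\Theta K^{-2\tau-1}$ and
$l\,(P\circ H)=\mu\rho g+O((1+\Theta)K^{-2\tau-2})$. Then
\[
K^{2\tau+1}\|P\|_{K,j_0,\infty}\le C\Theta\,\C(h)+(1+\Theta)\N^C/K .
\]
\end{lemma}
\begin{proof}
Differentiate $(\mu\rho g/l)\circ H^{-1}$. The term in which all
derivatives fall on $g$ contains only $\mu\rho/l$ and $(DH)^{-1}$, on the
support of $\rho$. Every other term gains a factor $1/K$.
\end{proof}

By (N3), the left side controls $\|P\|_{B^{2\tau+1}_{\infty,1}}$.

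\subsection{Lowering the cost}
\begin{lemma}\label{soften}
There is $C_1$ with the following property. Let $0<\delta<1$, let $h$ be
admissible with bound $\N\ge1/(\delta(1-\delta))$, and let $k$ be a resonance
with $K=|k|\ge\N^{C_1}$. Then there is a smooth $\tilde h$, with
$\tilde l>0$ and with bound $K^{C_1}$, such that
\begin{gather*}
\C(\tilde h)\le(1-\delta^2)\,\C(h),\\
K^{2\tau+1}\|U_{\tilde h}-U_h\|_{K,j_0,\infty}\le C\delta(1-\delta)^{-C}\C(h).
\end{gather*}
It is admissible if $k$ is large enough, and always if $d=1$.
\end{lemma}
\begin{proof}
Let
\[
w_0=\frac{\delta\sin(2\pi k\cdot\theta)}{2\pi\,k\cdot\alpha},\qquad
v_0=\nabla w_0,\qquad a=\Delta w_0,\qquad f^\circ=f\circ(\id+\alpha w_0).
\]
Then $v_0=O(K^{-\tau-1})$,
$\|a\|_{K,j_0,\infty}\le C\delta K^{-2\tau-1}$ and
$\nabla a=O(K^{-3\tau-1})$. Solve
\[
\nabla\chi_1=\mu/A-1,\qquad\nabla^-\chi_3=\mu(\rho-1),\qquad
\nabla\chi_2=\chi_3/A-\chi_1,
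\]
with $\av{\chi_1}=\av{\chi_2}=0$, and with the constant in $\chi_3$ chosen
so that $\av{\chi_3/A}=0$. If $j_1$ is large, the $\chi_i$ are bounded by
$\N^C$ in $C^{j_0+1}$. Define $\tilde h=w+h\circ\Phi$ by
\[
w=w_0+(v_0)_-(S_K\chi_1)^\circ+a\,(S_K\chi_2)^\circ .
\]
Then $w-w_0=O(K^{-\tau-1})$ and $1+\partial w\ge(1-\delta)/2$. The
truncation $S_K$ ensures that $\tilde h$ has bound $K^C$.

If $f$ is bounded by $\N^C$ in $C^{j_0+1}$, the differences
$(S_Kf)^\circ-f^\circ$, $(f^\circ)_\pm-(f_\pm)^\circ$ and
$f\circ\Phi-f^\circ$ are $O(K^{-\tau-1})$. So, modulo $O(K^{-2\tau-2})$, we
find successively
\begin{align*}
v&=v_0(1+\nabla\chi_1)^\circ+a(\chi_1+\nabla\chi_2)^\circ
=v_0(\mu/A)^\circ+a(\chi_3/A)^\circ,\\
(A\circ\Phi)v&=\mu v_0+a\chi_3^\circ,\\
\nabla^-\big((A\circ\Phi)v\big)&=a(\mu+\nabla^-\chi_3)^\circ=\mu\,a\,(\rho\circ\Phi).
\end{align*}
Also $R_1=O(K^{-2\tau-2})$. With $P=U_{\tilde h}-U_h$, identity \eqref{key}
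gives
\[
l\,(P\circ H)=-\mu\rho\,(a\circ\Phi^{-1})+O(K^{-2\tau-2}).
\]
Lemma~\ref{cost} applies with $\Theta=C\delta(1-\delta)^{-C}$, and its last
term is absorbed when $C_1$ is large.

Up to errors $\N^C/K$ in the sup norm,
$\tilde l=l\,(1+\delta\cos2\pi k\cdot\theta)$ and
$\tilde A=A\,(1+\delta\cos2\pi k\cdot\theta)^2$. The averages of
$(1+\delta\cos)^2$ and $(1+\delta\cos)^{-2}$ are $1+\delta^2/2$ and
$(1-\delta^2)^{-3/2}$. Integrating the oscillating parts by parts, we find
that, up to $\N^C/K$,
\[
\C(\tilde h)/\C(h)=(1+\delta^2/2)(1-\delta^2)^{3/2}
\le(1-\delta^2)(1-\tfrac38\delta^4).
\]
This gives the bound on $\C(\tilde h)$. Finally,
\[
D\tilde h-(\tilde l-1)\gamma=(Dh-(l-1)\gamma)\circ\Phi+(l\circ\Phi)(Dw-\gamma\,\partial w).
\]
The last term tends to $0$ as $k\to\infty$, and it vanishes if $d=1$.
\end{proof}

\begin{lemma}\label{background}
For every $\ep>0$ there is an admissible $h$ with
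$\|U_h\|_{B^{2\tau+1}_{\infty,q}}<\ep$ and $\C(h)<\ep$. In case (b) there is
a sequence of such $h$, with bounds $\N\to\infty$, along which
$\C(h)\log^3\N\to0$.
\end{lemma}
\begin{proof}
Write $\|\cdot\|$ for the Besov norm and let $\delta\le\frac12$. In
Lemma~\ref{soften}, $\|U_{\tilde h}-U_h\|\le C\delta\,\C(h)$, and
$U_{\tilde h}-U_h\to0$ uniformly as $k\to\infty$. So its low dyadic blocks
tend to zero, while the high blocks of the smooth function $U_h$ are small.
Thus, for large $k$,
\[
\|U_{\tilde h}\|^q\le\|U_h\|^q+(C\delta\,\C(h))^q .
\]
Iterating from $h=0$, we obtain $\C(h_n)\le(1-\delta^2)^n$ and
\[
\|U_{h_n}\|^q\le\sum_{i\ge0}\big(C\delta(1-\delta^2)^i\big)^q\le C^q\delta^{q-2}.
\]
Since $q>2$, the first claim follows by taking $\delta$ small and then $n$
large.

In case (b), $Q_{j+2}\le CQ_j^{\tau^2}$, so there is a resonance between
$\N^{C_1}$ and $\N^C$. Hence there is $C_2\ge2$, independent of $\delta$,
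such that $\tilde h$ can be taken with bound $\N^{C_2}$. Now choose $\delta$
with $1-\delta^2=C_2^{-4}$, and iterate from an $h_0$ given by the first
claim with a smaller $\ep$. Then $\log\N_n=C_2^n\log\N_0$ and
$\C(h_n)\le C_2^{-4n}\C(h_0)$. The force changes in total by at most
$C\,\C(h_0)$.
\end{proof}

\subsection{The averaged equation}
We consider a sequence of data $(h,\N,K,T,F)$, with $h$ admissible,
$T\ge K\to\infty$, and $F$ smooth with $\|F\|_{K,j_0+1,\infty}$ bounded. We
assume $K\ge\N^{C_3}$, with $C_3$ so large that all the quantities $\N^C/K$
below tend to zero. Put
\begin{equation}\label{W}
U=U_h+\partial W,\qquad W\circ H=\mu(KT)^{-2}\rho F,
\end{equation}
so that $l\,(\partial W\circ H)=\mu(KT)^{-2}\partial(\rho F)$.

Suppose that \eqref{hull} has a continuous solution for $U$. Then
$\lambda=0$, and the solution can be written as $w+h\circ\Phi$ with $w$
continuous. Fix a base point $\sigma$, which may depend on $K$. For
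$t\in\R$, the \emph{orbit} with parameter $t$ is defined by
\begin{gather*}
X_n=K\big(t+w(\sigma+t\alpha+n\beta)\big),\qquad
\theta_n=\sigma+n\beta+\alpha X_n/K,\\
Y_n=T\mu^{-1}A(\theta_n)(X_{n+1}-X_n).
\end{gather*}
By Lemma~\ref{unique}(ii), each $X_n$ is an increasing homeomorphism of $t$.
So orbits do not cross. Put
$f_K(n,X)=K^{-1}\partial F(\sigma+n\beta+\alpha X/K)$.

\begin{lemma}\label{averaging}
Let $f(s,X)$ be smooth and bounded. Suppose that $f_K(n,X)-f(n/T,X)$ and its
$X$-derivative tend to $0$, uniformly for bounded $(n/T,X)$.
\begin{itemize}
\item[(i)] Take orbits for which $(n/T,X_n,Y_n)$ is bounded for some
$n=n(K)$. Along a subsequence, $(X_n,Y_n)-(X,\dot X)(n/T)\to0$ uniformly for
bounded $n/T$, where $\ddot X=-f(s,X)$.
\item[(ii)] If two distinct orbits have the same limit $X$, their
difference, suitably normalized, converges in the same sense, along a
subsequence, to a non-zero solution of $\ddot Z=-f_X(s,X(s))Z$.
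\end{itemize}
\end{lemma}
\begin{proof}
Identity \eqref{key} reads
\begin{equation}\label{disc}
\begin{split}
X_{n+1}-X_n&=T^{-1}(\mu/A)(\theta_n)\,Y_n,\\
Y_n-Y_{n-1}&=-T^{-1}\big[\rho(\theta_n)f_K(n,X_n)+\varepsilon_n\big],
\end{split}
\end{equation}
where $\varepsilon_n=K^{-1}F\,\partial\rho+KT^2R_1/\mu$. We have
$|\varepsilon_n|\le\N^C(1+Y_n^2+Y_{n-1}^2)/K$. The first derivatives of
$\varepsilon_n$ with respect to $(X_{n-1},X_n,Y_{n-1},Y_n)$ are at most
$C\N^C/K$ on bounded sets. From \eqref{exact} we also have
$|Y_{n\pm1}|\le\N^C(1+|Y_n|)$. Hence $\varepsilon_n\to0$, and the increments
tend to zero, up to and including the first exit from any fixed bounded set.

The weights $g=\mu/A$ and $g=\rho$ are non-negative, and $g-1=\nabla\chi$
with $|\chi|\le\N^C$. While $X_n$ stays bounded,
$|g(\theta_n)-g(\sigma+n\beta)|\le C\N^C/K$. So
$T^{-1}\sum_{n_1\le n<n_2}g(\theta_n)-(n_2-n_1)/T\to0$, uniformly on bounded
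time intervals.

Since $f$ is bounded, summing \eqref{disc} shows that the orbit stays
bounded on bounded intervals of $n/T$, and that it is asymptotically
equicontinuous. We pass to the limit in the summed equations and obtain (i).

For (ii), subtract the two systems and normalize the difference
$(\delta X,\delta Y)$ by $|\delta X_0|+|\delta Y_0|=1$. It solves a linear
system with coefficients $T^{-1}(\mu/A)(\theta_n)$ and
$-T^{-1}\rho(\theta_n)(f_X+o(1))$, plus terms with coefficients $o(1/T)$.
Gronwall's inequality bounds it, and we conclude as before.
\end{proof}

\subsection{Breakdown in case (a)}
We first fix some objects which do not depend on $h$. Let
$\varrho_0=c_0/4$ and $t_1=\min(\varrho_0,\varrho_0/(12|\alpha|))$. Choose
$\varrho_1>0$ with $|\gamma|\varrho_1\le\frac14$ and
$(1+|\alpha||\gamma|)\varrho_1\le\varrho_0/4$, and let $L$ correspond to
$\varrho_1$ in Lemma~\ref{lattice}(ii).

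Let $\phi_1\in C_c^\infty(\R)$ equal $u^2/2$ on $[-1,1]$. Let
$\phi_2\in C_c^\infty(\{|z|<\varrho_0\})$ equal $1$ for $|z|\le\varrho_0/2$.
For $\varrho\le t_1$, to be fixed below, put
$\phi(z)=\varrho^2\phi_1(\gamma\cdot z/\varrho)\phi_2(z)$. Then
$|\partial\phi|\le C\varrho$. Take a smooth $\chi\ge0$, supported in
$[-\varrho/4,\varrho/4]$, with $\int\chi=4/t_1$.

Fix $h$ as in Lemma~\ref{background}. In \eqref{W} take $T=K^d$ and
\[
F(\theta)=\sum_{j\in\Z,\,m\in\Z^d}\chi(j/T)\,\phi\big(K(\theta-j\beta-m)\big).
\]
The terms have disjoint supports, because $\Lambda_K$ is $c_0$-separated. So
$\|F\|_{K,j_0+1,\infty}\le C$ once $\varrho$ is fixed. By Lemma~\ref{cost},
$\|U\|_{B^{2d+1}_{\infty,q}}\le C\ep$ for large $K$.

Suppose that there is a continuous solution for arbitrarily large $K$. Since
$\av{\nabla w}=0$, there is $\theta^*$ with $\nabla w(\theta^*)=0$. Take
$\sigma=\Phi(\theta^*)$, so that one orbit has $X_0=Y_0=0$. Along a
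subsequence, $(K\sigma,0)+\Lambda_K$ converges to a translated lattice
$\Lambda$. Lemma~\ref{averaging} applies with
\[
f(s,X)=\sum_{(z,s')\in\Lambda}\chi(s-s')\,\partial\phi(z+\alpha X).
\]
The limits of orbits do not cross each other.

At most $C$ terms of $f$ are non-zero in the box $|s|\le L+1$, $|X|\le2$. So
along any arc of a solution inside the box, $\dot X$ changes by at most
$C\varrho/t_1$. We fix $\varrho$ so that this is at most $1/(8L+8)$. The limit
$X^0$ of the orbit above then satisfies $|X^0|,|\dot X^0|\le\frac18$ for
$|s|\le L+1$.

Choose $(z_0,s_0)\in\Lambda$ with $|z_0|\le\varrho_1$ and $|s_0|\le L$, and
put $X^*=-\gamma\cdot z_0$. We claim that, for large $K$ and
$n=\lfloor s_0T\rfloor$, every orbit with $|X_n|\le\frac12$ has $|Y_n|<1$.
Otherwise, by continuity in $t$, there is a limit $X$ with
$|X(s_0)|\le\frac12$ and $|\dot X(s_0)|=1$. One of $X(s_0\pm1)$ is then at
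least $\frac38$ and the other is at most $-\frac38$. So $X$ crosses $X^0$,
which is impossible.

Hence there are limits $X^+\ge X^-$ with $X^\pm(s_0)=X^*\pm\varrho/2$, and
with $|\dot X^\pm|\le2$ for $|s-s_0|\le1$. For $|s-s_0|\le t_1$ we have
$|X^\pm-X^*|\le3t_1$, and so $|z_0+\alpha X^\pm|\le\varrho_0/2$. By
separation, only the term $(z_0,s_0)$ of $f$ acts there. Where
$\chi(s-s_0)\ne0$ we have $|X^\pm-X^*|\le\varrho$, so this term equals
$\chi(s-s_0)(X^\pm-X^*)$. Thus $Z(u)=(X^+-X^-)(s_0+u)$ satisfies
\[
Z\ge0,\qquad Z(0)=\varrho,\qquad\ddot Z=-\chi Z\quad\text{on }[-t_1,t_1].
\]
By concavity, $Z\ge\frac34\varrho$ on the support of $\chi$. Therefore
\[
2\varrho\ge2Z(0)-Z(t_1)-Z(-t_1)=\int(t_1-|u|)\chi Z\,du
\ge\frac{3t_1}4\cdot\frac{3\varrho}4\cdot\frac4{t_1}=\frac94\varrho .
\]
This contradiction proves case (a).

\subsection{Breakdown in case (b)}
Here $d=\alpha=1$ and $\tau>1$. Take $(h,\N)$ from the sequence in
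Lemma~\ref{background}, and a resonance $K=Q_j$ with
$\N^{C_3}\le K\le\N^C$. Let $Q=Q_{j+1}$ and $\eta=\|K\beta\|_\Z$. Then
$K\beta-\eta\in\Z$ and $1/(2Q)<\eta<1/Q$. In \eqref{W} take
\[
F=\frac{\cos2\pi K\theta}{4\pi^2},\qquad
T=K\Big\lfloor\frac Q{KL}\Big\rfloor,\qquad L=\log^{3/2}K .
\]
Lemma~\ref{cost} applies with $\Theta=CL^2$, and $L^2\C(h)\to0$. So
$\partial W\to0$ in $B^{2\tau+1}_{\infty,q}$. We may assume that $U$ has a
continuous solution for all large $K$, since otherwise we are done.

Put $y(t)=K\Phi(t)$, which is increasing, and $u=T\eta/K\le1/(KL)$. For any
points $t=t(K)$, take $\sigma=\Phi(t)$ and the orbit with $X_0=0$. For
integers $n$ and $i$,
\begin{equation}\label{y}
y(t+n\beta+i\eta)-y(t+n\beta)=X_{n+iK}-X_n+iK\eta .
\end{equation}
Note that $T\eta\to0$ and $K/T\to0$. Along a subsequence, $y(t)\to y_0$
mod $1$, and the limit equation in Lemma~\ref{averaging} is the pendulum
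\[
\ddot X=\frac1{2\pi}\sin2\pi(y_0+X).
\]
By \eqref{y}, all limits $X$ are non-decreasing.

\smallskip
\emph{Step 1: for large $K$, $|Y_0|<2$ for all $t$.}
The function $t\mapsto Y_0$ is continuous and has a zero. If the claim
fails, there is a limit with $|\dot X(0)|=2$. Conservation of energy gives
$\dot X\ge1$ at all times. By \eqref{y} with $i=3T/K$, $y$ increases by at
least $2$ on each of the $K$ arcs $[t+n\beta,t+n\beta+3u]$, $0\le n<K$.
These arcs are disjoint mod $1$, because
$\|n\beta\|_\Z>1/(2K)>3u$ for $0<n<K$. This contradicts $y(t+1)=y(t)+K$.

\smallskip
\emph{Step 2: $H\circ\Phi$ strongly contracts some interval.}
Let $z(t)=y(t+\eta)-y(t)>0$. We claim that there is $\ep_1>0$ such that, for
large $K$ and all $t$,
\begin{equation}\label{convex}
y(t+u)-y(t-u)\le\ep_1\ \Longrightarrow\ z(t+u)+z(t-u)\ge3z(t).
\end{equation}
Otherwise, take a sequence of counterexamples with $y(t+u)-y(t-u)\to0$. By
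Step 1 the orbits have a limit. It is constant on $[-1,1]$, so $X\equiv0$ and
$y_0\in\frac12\Z$. The orbit through $\Phi(t+\eta)$ is
$(X_{n+K}+K\eta,Y_{n+K})$, so it has the same limit. The difference of the
positions is $z(t+n\beta)$, which equals $z(t\pm u)$ at $n=\pm T$.

Lemma~\ref{averaging}(ii) gives a non-zero solution $Z\ge0$ of
$\ddot Z=\pm Z$ on $\R$. The sign must be $+$. Then $Z>0$ and
$Z(1)+Z(-1)=2\cosh(1)Z(0)>3Z(0)$. This is a contradiction, and
\eqref{convex} is proved.

The average over $t$ of $y(t+Lu)-y(t)$ is $KLu\le1$. So there is an interval
of length $Lu$ on which $y$ increases by at most $1$. Cut it into cells of
length $u$. At most $3/\ep_1$ of them carry an increase larger than
$\ep_1/3$. Hence there is an interval of length $cLu$ on which $z\le1$ and
the hypothesis of \eqref{convex} holds. Iterating
$z(t)\le\frac23\max z(t\pm u)$, we get $z\le e^{-cL}$ on its middle third,
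with a smaller $c$.

Put $\psi=H\circ\Phi$. Since $u/\eta\to\infty$, we have found an interval
$I_1$ of length $20\eta$ such that $\psi(I_1)$ has length at most
$\ep_2=Ce^{-cL}$.

\smallskip
\emph{Step 3: adding a bump.}
By averaging, there is $t_0$ such that $I=\psi([t_0,t_0+\eta])$ has length at
least $\eta$. Take a smooth periodic $W_1\ge0$, supported in the interior of
$I$ mod $1$, with $\|W_1'\|_{C^{j_0}}\le C\eta$ and
$W_1(x_0)=\eta^{j_0+2}$ at some $x_0\in I$. We show that $U-W_1'$ has no
continuous solution for large $K$. This will finish the proof.

Suppose that it has one, and let $\hat\psi$ be the corresponding map $H$.
The circle homeomorphisms $x\mapsto\psi(\psi^{-1}x+\beta)$ and
$x\mapsto\hat\psi(\hat\psi^{-1}x+\beta)$ have the same irrational rotation
number, so they agree at some point. Their orbits through this point are
equilibria for $U$ and for $U-W_1'$. They coincide, forwards and backwards,
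until they meet the support of $W_1$.

Two visits to this support are at least $Q$ steps apart, because
$\|n\beta\|_\Z\ge\eta$ for $0<n<Q$. So, after changing the phase of
$\hat\psi$, the maps $\psi$ and $\hat\psi$ agree at $Q$ consecutive points of
an orbit of the rotation. By the three distance theorem, these points cut the
circle into arcs of length at most $2\eta$. Therefore
$|\psi^{-1}-\hat\psi^{-1}|\le2\eta$.

Let $a_n=\psi(t_0+n\beta)$ and
$b_n=\hat\psi(\hat\psi^{-1}(x_0)+n\beta)$. Then
$|\psi^{-1}(b_n)-t_0-n\beta|\le5\eta$ for all $n$. There are
$-Q<n_1<0<n_2<Q$ such that each $t_0+n_i\beta$ lies within $2\eta$ of the
center of $I_1$ mod $1$. Hence $|a_{n_i}-b_{n_i}|\le\ep_2$. Moreover,
$W_1(a_n)=0$ for $|n|<Q$.

Let $\mathscr S$ and $\hat{\mathscr S}=\mathscr S+\sum W_1$ be the energies
of segments indexed by $[n_1,n_2]$, with the potential counted at the
interior sites. Moving the endpoints of $a$ or $b$ by $\ep_2$ changes these
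energies by at most $C\ep_2$. By Lemma~\ref{unique}(iv), applied to both
systems,
\[
\mathscr S(b)+W_1(x_0)\le\hat{\mathscr S}(b)\le\hat{\mathscr S}(a)+C\ep_2
=\mathscr S(a)+C\ep_2\le\mathscr S(b)+2C\ep_2 .
\]
So $\eta^{j_0+2}\le C\exp(-c\log^{3/2}K)$. Since $\eta\ge cK^{-\tau}$, this is
false for large $K$. Theorem~\ref{sharp} is proved. \qed

\section{Consequences}
We say that \emph{KAM holds} in a space $\mathcal X$, for the exponent
$\tau$, if the following is true: whenever $\omega\alpha$ satisfies
\eqref{dio} for some $\nu>0$, equation \eqref{hull} has a continuous solution
for every smooth $U$ which is small enough in $\mathcal X$.

\begin{corollary}\label{classification}
Let $\tau\ge d\ge1$, $r>0$, $1<p\le\infty$ and $1\le q\le\infty$. KAM holds
in $B^r_{p,q}$ if and only if
\[
r>2\tau+1,\qquad\text{or}\qquad r=2\tau+1\ \text{ and }\ q\le2 .
\]
KAM holds in $C^{2\tau+1}$ if and only if $2\tau$ is an integer. If $\tau=d$,
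these statements are true for each individual frequency satisfying
\eqref{dio}.
\end{corollary}
\begin{proof}
In the listed cases $B^r_{p,q}\subset B^{2\tau+1}_{p,2}$, and
Theorem~\ref{main} applies with $h_0=0$. In the other cases
$B^{2\tau+1}_{\infty,q'}\subset B^r_{p,q}$ for some $q'>2$, and
Theorem~\ref{sharp} applies as soon as there is a frequency satisfying its
hypotheses.

For $\tau=d$ these are the badly approximable vectors. For $\tau>d$, let
$\beta_1$ have partial quotients $a_{j+1}=\lceil Q_j^{\tau-1}\rceil$. Then (b)
holds, and so does \eqref{dio} for $k\in\Z\times\{0\}$. Since
$\sum|k|^{-\tau}<\infty$, the Borel-Cantelli lemma gives \eqref{dio} for
almost every $(\beta_2,\dots,\beta_d)$.

Finally, $C^{2\tau+1}\subset B^{2\tau+1}_{2,2}$ if $2\tau$ is an integer, and
$C^{2\tau+1}=B^{2\tau+1}_{\infty,\infty}$ otherwise.
\end{proof}

\begin{remark}
Two cases are not covered. We have not treated the spaces
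$B^{2\tau+1}_{1,q}$. For $\tau>d$, we do not determine the threshold of an
individual frequency which does not satisfy (b).
\end{remark}

\end{document}
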